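# Strict concavity of the free energy of planar directed polymers at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the point-to-point free energy of the lattice directed polymer in dimension 1+1 is strictly concave, at every positive temperature and for arbitrary i.i.d. site or bond weights with $2+\varepsilon$ moments. This settles the curvature conjecture for the quenched rate function in this dimension and gives the law of large numbers for the polymer endpoint. At zero temperature, the same proof shows that the percolation cone is the only possible flat piece of the last-passage shape function.

## 1. Introduction

### 1.1 Results

A *path* on $[s,t]$ is a sequence of integers $\pi_s,\dots,\pi_t$ with steps in $\{0,1\}$. The step from $(t,x)$ to $(t+1,x+e)$ has weight $\omega^e_{t,x}$, and $H(\pi)$ is the total weight of $\pi$. We assume only:

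> The pairs $(\omega^0_{t,x},\omega^1_{t,x})$, $(t,x)\in\mathbb Z^2$, are i.i.d. and have a finite moment of some order $p>2$.

This includes *site disorder* ($\omega^0=\omega^1$) and *bond disorder* ($\omega^0,\omega^1$ i.i.d.). For $\beta\in(0,\infty]$ write
$$\bigoplus_i y_i=\beta^{-1}\log\sum_i e^{\beta y_i}\quad(\beta<\infty),\qquad \bigoplus_i y_i=\max_i y_i\quad(\beta=\infty).$$
Let $F(z,z')=\bigoplus_{\pi:z\to z'}H(\pi)$. The free energy is
$$g_\beta(v)=\lim_{n\to\infty}n^{-1}\,\mathbb E F\big((0,0),(n,\lfloor nv\rfloor)\big),\qquad v\in[0,1].$$
It is concave and continuous.

**Theorem 1.**

(a) For every $\beta<\infty$, the function $g_\beta$ is strictly concave on $[0,1]$.

(b) If $g_\infty$ is affine on a nondegenerate interval, then $\bar\omega^e=\operatorname{ess\,sup}\omega^e$ is finite for $e=0,1$, and $g_\infty(v)=(1-v)\bar\omega^0+v\bar\omega^1$ on that interval.

For $\beta<\infty$ and $h\in\mathbb R$, let $\mu_n^h$ be the probability measure on $n$-step paths from the origin proportional to $e^{\beta H(\pi)+h\pi_n}$. By [12], almost surely the law of $\pi_n/n$ under $\mu_n^h$ satisfies a large deviation principle with rate function
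$$J_h(v)=\Lambda(h)-\beta g_\beta(v)-hv,\qquad \Lambda(h)=\max_v\,(\beta g_\beta(v)+hv).$$
Part (a) therefore has the following consequence.

**Corollary 2.** The rate function $J_h$ is strictly convex, and $\Lambda$ is continuously differentiable. For each $\delta>0$ there is $c>0$ such that, almost surely,
$$\mu_n^h\big(|\pi_n/n-\Lambda'(h)|\ge\delta\big)\le e^{-cn}\quad\text{for all large }n.$$
For site or bond disorder and $h=0$, the usual polymer endpoint $2\pi_n-n$ has speed zero, by symmetry.

For site disorder, the set $\{g_\infty=\bar\omega\}$ is the percolation cone. It is a nondegenerate interval exactly when $\mathbb P(\omega=\bar\omega)$ exceeds the threshold $\vec p_c$ of oriented site percolation ([5]; see [7, §2.3]). Part (b) thus gives a complete criterion.

**Corollary 3.** In the corner growth model, $g_\infty$ is strictly concave outside the percolation cone. It is strictly concave on $[0,1]$ if and only if $\mathbb P(\omega=\bar\omega)\le\vec p_c$.

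### 1.2 Previous work and what is new

Strict convexity of the polymer rate function is the *curvature conjecture* [2, Open Problem 9.3]. Junk [9] proved that the rate function agrees with that of the random walk near the origin, for bounded bond disorder in spatial dimension $d\ge3$, in the interior of the high-temperature phase. He pointed out that in strong disorder even the law of large numbers was unknown. In dimension 1+1, nondegenerate site disorder is strong at every temperature. There, strict concavity was known for exactly solvable weights, such as the log-gamma polymer [14] and exponential last-passage percolation [13].

At zero temperature there has been recent progress. A manuscript of OpenAI [11] gives strict convexity and differentiability of the limit shape in planar first-passage percolation with exponential weights; see [8, §1.4] for subsequent work. Janjigian, Rassoul-Agha and Seppäläinen [7] proved differentiability for the corner growth model with general weights. They have also announced a forthcoming proof of strict concavity for that model by the method of [11], stated for atomless weights in [8, Remark 3.3].

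To our knowledge, Theorem 1(a) and Corollary 2 are the first such results for lattice polymers with general weights. Theorem 1(b) includes the announced zero-temperature statement, and it allows atoms and bond disorder. We do not treat $d\ge2$, and we do not obtain a quantitative curvature bound.

Our proof shares three features with the strategy of [11]: stationary cocycles, long paths in the extreme directions of a hypothetical flat piece, and a contraction between scales. It uses no result of [7, 8, 11]. The new tool is a free energy $\Phi$ averaged over independent stationary boundary conditions. It is local, it satisfies an exact path-crossing inequality, and it is a martingale under extension in time. These properties hold at every temperature.

### 1.3 Outline

Suppose that $g_\beta$ has a maximal flat piece $[u_-,u_+]$. We define a quantity $\sigma(w)$, the cost of confining a path to a tube of width and length of order $w$ in an interior direction.

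1. The martingale property bounds upper fluctuations of $\Phi$ in terms of $\sigma$ (Section 4).
2. Near-optimal paths in the directions $u_\pm$ are almost straight. Cutting them shows that a tube in such a direction, $K$ times longer than it is wide, costs only about $K^\alpha\sigma$, with $\alpha<1$ (Section 5).
3. Short pieces of these tubes are therefore cheap. Zigzagging along them confines a path in an interior direction at cost $o(\sigma)$ (Sections 6 and 7).

This forces $\sigma(w)\to0$, whereas entropy gives $\sigma(w)\ge\beta^{-1}\log2$.

**Conventions.** We write $g=g_\beta$ and $1/\infty=0$. *Dyadic* means belonging to $\{1,2,4,\dots\}$. Constants $c,C$ may depend on $\beta$, the weight law and the flat piece. Dependence on a parameter $K$ is shown as $C_K$. *Row* $t$ is the collection of weights $\omega^e_{t,\cdot}$.

## 2. Preliminaries

A *family* $\Gamma$ is a finite nonempty set of paths on a common interval $[s,t]$. Put $F(\Gamma)=\bigoplus_{\pi\in\Gamma}H(\pi)$. For functions $a,b:\mathbb Z\to\mathbb R$, put
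$$\langle a,\Gamma,b\rangle=\bigoplus_{\pi\in\Gamma}\big[a(\pi_s)+H(\pi)+b(\pi_t)\big].$$

Two paths that change order share a vertex. Families $\Gamma_1,\Gamma_2$, possibly on different time intervals, *cross* if every path in $\Gamma_1$ shares a vertex with every path in $\Gamma_2$. Exchange the continuations of each such pair at its first common vertex. This produces families $\Gamma_{12},\Gamma_{21}$, where paths in $\Gamma_{ij}$ start as in $\Gamma_i$ and end as in $\Gamma_j$. The exchange is injective on pairs and preserves total weight. Hence, for any boundary functions,
$$\langle a_1,\Gamma_1,b_1\rangle+\langle a_2,\Gamma_2,b_2\rangle\le\langle a_1,\Gamma_{12},b_2\rangle+\langle a_2,\Gamma_{21},b_1\rangle.\tag{1}$$

The next two lemmas are versions of estimates of Martin [10] and Alexander [1].

**Lemma 4.** Let $X_{i,j}\ge0$ satisfy $\mathbb P(X_{i,j}>y)\le q(y)$. Suppose that the sequences $X_{i,\cdot}$ with $i$ even are independent, and likewise those with $i$ odd. Then, with the maximum over paths starting at $j_0=0$,
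$$\mathbb E\max_{j}\sum_{i=0}^{N-1}X_{i,j_i}\le CN\int_0^\infty\sqrt{q(y)}\,dy .$$

*Proof.* By integrating over $y$, it suffices to treat indicators of events of probability at most $q$, with $i$ restricted to one parity. Given $i_1<\dots<i_k$, and setting $i_0=0$, there are at most $\prod_l(i_l-i_{l-1}+1)\le(2N/k)^k$ choices of $(j_{i_1},\dots,j_{i_k})$. Thus
$$\mathbb P(\max\ge k)\le\binom Nk(2Nq/k)^k\le(2eN^2q/k^2)^k.$$
The expectation is at most $\sum_{k\ge1}\min(1,2eN^2q/k^2)\le CN\sqrt q$. ∎

Let $f_n(x)=\mathbb EF((0,0),(n,x))$, interpolated linearly on $[0,n]$.

**Lemma 5.** There is $\gamma\in(3/4,1)$ such that $0\le ng(x/n)-f_n(x)\le Cn^\gamma$. Moreover, for all $n,N\ge1$,
$$\mathbb E\max_{\pi:\,\pi_0=0}\Big|\sum_{i=0}^{N-1}\Big[F(z_i,z_{i+1})-ng\Big(\frac{\pi_{(i+1)n}-\pi_{in}}n\Big)\Big]\Big|\le CNn^\gamma,\qquad z_i=(in,\pi_{in}).\tag{2}$$

*Proof.* We first prove (2) with each summand centred at its mean. Truncate the weights to $[-n^{1/4},n^{1/4}]$. By Lemma 4, the expected maximal error, including the error in the centring, is at most $CNn^{1-(p-2)/8}$. For a fixed sequence $(z_i)$, changing one row changes the truncated sum by at most $2n^{1/4}$. There are $(n+1)^N$ sequences, so the bounded differences inequality bounds the expected maximum by $CNn^{3/4}\sqrt{\log 2n}$. Both bounds are at most $CNn^\gamma$ for some $\gamma<1$.

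Apply (1) to the paths $(0,0)\to(n,x+1)$ and $(0,1)\to(n,x)$. This gives $f_n(x+1)+f_n(x-1)\le2f_n(x)$, so $f_n$ is concave. Concatenation gives $f_{n+m}(x+y)\ge f_n(x)+f_m(y)$. This extends to real $x,y$ by random rounding and concavity. Hence $g(v)=\sup_nf_n(nv)/n$.

Finally, decompose paths according to $(z_i)$. The first paragraph and concavity give
$$f_{Nn}(Nnv)\le Nf_n(nv)+CNn^\gamma+\beta^{-1}N\log(n+1).$$
Letting $N\to\infty$ proves the first assertion, and then (2) follows. ∎

**Standing assumption.** From now on, $g$ is affine on a nondegenerate interval. Subtracting constants from $\omega^0$ and $\omega^1$ subtracts an arbitrary affine function from $g$. We may therefore assume
$$g\le0,\qquad\{g=0\}=[u_-,u_+],\qquad\rho:=u_+-u_->0.$$

**Lemma 6 (extreme directions are straight).** Let $u\in\{u_-,u_+\}$ and $\delta>0$. There is a dyadic $k$ with the following property. For $L\in k\mathbb N$, let $\mathcal S_L$ be the set of paths from $(0,0)$ to $(L,\lfloor uL\rfloor)$ with
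$$V(\pi):=\sum_{l=0}^{L/k-1}|\pi_{(l+1)k}-\pi_{lk}-uk|\le\delta L .$$
Then for each $\varepsilon>0$ we have $\mathbb P(F(\mathcal S_L)\ge-\varepsilon L)\ge3/4$ for all large $L\in k\mathbb N$.

*Proof.* Take $u=u_+$; the other case is symmetric. There is $c=c(\delta)>0$ with $g(v)\le-c$ for $v\ge u+\delta/8$. Thus $(v-u)_+\le\delta/8-g(v)/c$ on $[0,1]$. If $y_l$ is the slope of $\pi$ on $[lk,(l+1)k]$, then
$$V(\pi)\le1+2k\sum_l(y_l-u)_+\le1+\frac{\delta L}4-\frac{2k}c\sum_lg(y_l).$$
For large $L$, paths with the given endpoints that lie outside $\mathcal S_L$ therefore have $k\sum_l g(y_l)\le-c\delta L/4$. By (2), their joint free energy is at most
$$-c\delta L/4+\beta^{-1}(L/k)\log(k+1)+Y,\qquad Y\ge0,\quad\mathbb EY\le CLk^{\gamma-1}.$$
For large $k$, this is at most $-c\delta L/8$ with probability at least $0.9$. On the other hand, $F((0,0),(L,\lfloor uL\rfloor))/L\to0$ in probability, by (2). The claim follows. ∎

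## 3. Stationary boundary conditions

To *place* a function $a$ at time $s$ means to define
$$a_t(y)=\bigoplus_x\big[a(x)+F((s,x),(t,y))\big],\qquad t\ge s.$$
To place $b$ at time $s$ means to define $b_t(x)=\bigoplus_y[F((t,x),(s,y))+b(y)]$ for $t\le s$. The following construction is the weak-limit method of [3]; see also [6].

**Lemma 7.** There is a random function $a$, independent of $\omega$, such that, when it is placed at time $0$,
$$\mathbb Ea_t(y)=0,\qquad a_t(y+\cdot)-a_t(y)\overset d=a\qquad\text{for all }t\ge0,\ y\in\mathbb Z.$$
There is a random function $b$ with the same properties for $t\le0$.

*Proof.* Fix a closed square $Q$ inside the open cone $\{(t,x):u_-t<x<u_+t\}$. Let $Z_n$ be uniform on $nQ\cap\mathbb Z^2$ and independent of $\omega$. Put
$$\psi_n(z)=F(-Z_n,z)-F(-Z_n,0),$$
which is defined for each fixed $z$ once $n$ is large.

The increment of $\psi_n$ along an edge is at least the weight of that edge. Its mean telescopes to $O(n)$ boundary terms divided by $|nQ\cap\mathbb Z^2|$. Each term is $O(n^\gamma)$ by Lemma 5, so the mean tends to $0$. The increments are therefore tight.

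Let $(\omega,\psi)$ be a subsequential weak limit of $(\omega,\psi_n)$. The law of $Z_n$ is asymptotically shift invariant, so $\omega$ and the increments of $\psi$ are jointly stationary. The recursion
$$\psi(t+1,y)=\big[\psi(t,y)+\omega^0_{t,y}\big]\oplus\big[\psi(t,y-1)+\omega^1_{t,y-1}\big]$$
passes to the limit. So does the independence of $\psi(0,\cdot)$ from the rows $t\ge0$.

By Fatou's lemma, the increments are integrable and $\mathbb E\psi(1,e)\le0$ for $e=0,1$. The map $z\mapsto\mathbb E\psi(z)$ is linear, and $\mathbb E\psi(n,x)\ge f_n(x)$ by the recursion. Hence for $u_-<v<u_+$,
$$(1-v)\,\mathbb E\psi(1,0)+v\,\mathbb E\psi(1,1)\ge g(v)=0.$$
So both means vanish. Let $a$ have the law of $\psi(0,\cdot)$. For $b$, apply the same argument to $F(z,Z_n)-F(0,Z_n)$. ∎

Take $a,b,\omega$ independent, and define
$$\Phi(\Gamma)=\mathbb E\big[\langle a,\Gamma,b\rangle\,\big|\,\omega\big],\qquad M(w)=\mathbb E\bigoplus_{|x|\le w}[a(x)+b(x)].$$
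The functional $\Phi$ is increasing in $\Gamma$ and depends only on the weights used by $\Gamma$. It is translation covariant, because $a$ and $b$ have stationary increments and mean zero. It equals $F(\Gamma)$ when all paths of $\Gamma$ have the same two endpoints.

Averaging (1) over independent copies of $a$ and $b$ gives, for crossing families,
$$\Phi(\Gamma_1)+\Phi(\Gamma_2)\le\Phi(\Gamma_{12})+\Phi(\Gamma_{21}).\tag{3}$$

Let $\Gamma$ live on $[s,t]\subset[s',t']$. Its *extension* $\bar\Gamma$ consists of all paths on $[s',t']$ whose restriction lies in $\Gamma$. If $\mathcal F_{s,t}$ is generated by rows $s,\dots,t-1$, then
$$\mathbb E[\Phi(\bar\Gamma)\mid\mathcal F_{s,t}]=\Phi(\Gamma).\tag{4}$$
Indeed, place $a$ at $s'$ and $b$ at $t'$, so that $\langle a,\bar\Gamma,b\rangle=\langle a_s,\Gamma,b_t\rangle$. The functions $a_s,b_t$ are independent of each other and of $\mathcal F_{s,t}$. They are copies of $a,b$ up to random additive constants of mean zero.

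In particular, the family of all paths of a given duration that start within $w$ of a given site has $\mathbb E\Phi=M(w)$.

## 4. The confinement cost and upper fluctuations

For $w\ge1$ and a lattice point $z=(t,x)$, the *tube* $T_v(z;w,n)$ is the family of paths on $[t,t+n]$ with $|\pi_s-x-v(s-t)|\le w$ throughout. We call $z$ its base, $v$ its slope, $w$ its radius and $n$ its duration. We omit $z$ when it is the origin.

Fix $v_1=u_-+\rho/3$, $v_2=u_-+2\rho/3$ and a dyadic $R\ge60/\rho$. For dyadic $w$, define
$$\sigma(w)=M(4w)-\min_{v\in\{v_1,v_2\}}\mathbb E\Phi(T_v(w,Rw)).$$
The interval $[-4w,4w]$ contains two disjoint translates of $[-w,w]$, and $x\oplus y\ge\frac{x+y}2+\beta^{-1}\log2$. Therefore
$$\sigma(w)\ge M(4w)-M(w)\ge\beta^{-1}\log2.\tag{5}$$

We also have
$$M(w)\le Cw^\gamma,\qquad\sigma(w)\le Cw^\gamma.\tag{6}$$
To see this, let $x^*$ maximize $a$ on $[-w,w]$. Choose $n\le Cw$ and $y$ with $(y-x)/n\in[u_-,u_+]$ for all $|x|\le w$. Then
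$$0=\mathbb Ea_n(y)\ge\mathbb Ea(x^*)+\mathbb Ef_n(y-x^*)\ge\mathbb Ea(x^*)-Cw^\gamma.$$
The same bound holds for $b$, and the bound on $M$ follows. For large $w$, the tube $T_v(w,Rw)$ contains all paths through the points $(jw/2,\lfloor vjw/2\rfloor)$, $0\le j\le2R$. Lemma 5 then gives $\mathbb E\Phi(T_v(w,Rw))\ge-Cw^\gamma$, which proves (6).

Fix $\alpha\in(\gamma,1)$ and $r\in(2,2/\alpha)$. Note that $r<3$ and $1/r<\alpha$. We regularize $\sigma$ by setting
$$S(w)=\max_{w'\text{ dyadic}}\kappa(w'/w)\max\{\sigma(w'),1/w'\},\qquad\kappa(y)=\min(y,y^{-\alpha}).$$
The maximum exists by (6). Clearly $S(w)\ge\max\{\sigma(w),1/w\}$. Since $\kappa(xy)\ge\kappa(x)\kappa(y)$, we have $S(w)\ge\kappa(w'/w)S(w')$. Together with (5), this gives, for dyadic $m$ and $w$,
$$m^{-1}S(w)\le S(mw)\le m^\alpha S(w),\qquad M(mw)-M(w)\le Cm^\alpha S(w).\tag{7}$$
Our goal is to prove that $\sigma(w)=o(S(w))$. The letters $w,W$ always denote dyadic numbers.

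**Lemma 8 (upper fluctuations).** Let $K\ge1$. Suppose that $\Gamma$ has duration at most $Kw$ and that its paths start within $Kw$ of a given site. Then
$$\|(\Phi(\Gamma)-M(w))_+\|_r\le CK^\alpha S(w).$$

*Proof.* For dyadic $n$, let $\Psi_n$ be $\Phi$ of the family of all paths on $[0,n]$ with $|\pi_0|\le n$. Put $D=\Psi_n-M(n)$, which has mean zero. By (4), Jensen's inequality and (7), it suffices to show $\|D_+\|_r\le CS(n)$.

For dyadic $m$ and $0\le i,j<m$, let $D_{ij}$ be the translate of $D$ by $(in,4jn)$. These variables are independent. The extension of each translated family to $[0,4mn]$ lies in the family defining $\Psi_{4mn}$. By (4),
$$\max_jD_{ij}\le\mathbb E\big[\Psi_{4mn}-M(n)\mid\mathcal F_{in,(i+1)n}\big].\tag{8}$$

Take expectations, and apply Jensen's inequality to the variable $D_{00}$. Using (7), we get
$$\mathbb E\max_{1\le j<m}(D_{0j})_+\le Cm^\alpha S(n).$$
Let $y>0$ and suppose $q=\mathbb P(D>y)>0$. Choosing $m\in[2/q,4/q]$ gives $y\le Cq^{-\alpha}S(n)$. Hence, for a fixed $r_0\in(1,1/\alpha)$, we have $\|D_+\|_{r_0}\le CS(n)$ at every dyadic scale $n$.

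Now choose instead $m\in[q^{-1/2},2q^{-1/2}]$. Let $Y$ count the indices $i$ with $\max_jD_{ij}>y$. It is binomial with mean in $[c,4]$, so each of its moments is bounded. Multiply (8) by the indicator that $i$ is counted, sum over $i$, and take expectations. Hölder's inequality and the $L^{r_0}$ bound at scale $4mn$ give
$$y\,\mathbb EY\le\mathbb E\big[(\Psi_{4mn}-M(n))Y\big]\le C\|(\Psi_{4mn}-M(n))_+\|_{r_0}\le Cm^\alpha S(n).$$
Thus $q\le C(y/S(n))^{-2/\alpha}$. Since $r<2/\alpha$, the lemma follows. ∎

**Lemma 9.** For $v\in\{v_1,v_2\}$, we have $\|(M(w)-\Phi(T_v(4w,Rw)))_+\|_r\le C\sigma(w)$.

*Proof.* The tube contains the three vertex-disjoint translates of $T_v(w,Rw)$ by $-3w,0,3w$. Their values $\Phi_1,\Phi_2,\Phi_3$ are i.i.d. By Jensen's inequality,
$$\mathbb E(\Phi_1-\mathbb E\Phi_1)_+\le\mathbb E\max(\Phi_1,\Phi_2)-\mathbb E\Phi_1\le M(4w)-\mathbb E\Phi_1\le\sigma(w).$$
The negative part of $\Phi_1-\mathbb E\Phi_1$ has the same mean, so $\mathbb E(M(w)-\Phi_1)_+\le2\sigma(w)$. By independence, $\mathbb P(M(w)-\max_i\Phi_i>y)\le(2\sigma(w)/y)^3$. Now use $r<3$. ∎

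## 5. Long tubes in the extreme directions

**Proposition 10.** There is a constant $C$ such that the following holds. Let $u\in\{u_-,u_+\}$, $K\in\mathbb N$ and $\lambda\ge1$. For all sufficiently large $W$, depending on $K$ and $\lambda$, the variable
$$\xi=\min\big\{(M(W)-\Phi(T_u(W,KW)))_+,\ \lambda S(W)\big\}$$
satisfies $\mathbb E\xi\le CK^\alpha S(W)$.

*Proof.* Let $\delta=\delta(K,\lambda)>0$ be small, as specified in Step 4, and take $k$ from Lemma 6. Put
$$w=\frac W{4R},\qquad\tau=Rw=\frac W4,\qquad n=KW-\tau,\qquad L=Nn+\tau .$$
Assume $w\ge1$ and $\tau\ge2k$. Then $k$ divides $\tau$, $n$ and $L$. We keep $W$ fixed and let $N\to\infty$. For $0\le i<N$, *block* $i$ is the time interval $[in,(i+1)n+\tau]$, of duration $KW$.

*Step 1: coding a path.* We attach three kinds of data to each $\pi\in\mathcal S_L$.

First, record $J_i=\lfloor\pi_{in}/n\rfloor$. This sequence starts at $0$ and has steps in $\{0,1\}$.

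Second, for $1\le i<N$, choose $v\in\{v_1,v_2\}$ such that $d=\pi_{in+\tau}-\pi_{in}-v\tau$ satisfies $|d|\ge\rho\tau/6\ge10w$. Choose $x\in w\mathbb Z$ within $w$ of $\pi_{in}+d/2$, and record the *probe*
$$P_i=T_v((in,x);4w,\tau).$$
Every path in $P_i$ starts weakly on one side of $\pi$ and ends weakly on the other, so it meets $\pi$. Also $|x-J_in|\le KW$. Given $J_i$, there are therefore at most $CK$ possible probes.

Third, put $j_0=0$, and call block $i$ *straight* if $|\pi_s-us-j_i\tau|\le2\tau$ throughout the block. In that case put $j_{i+1}=j_i$. Otherwise put $j_{i+1}=\lfloor(\pi_{(i+1)n}-u(i+1)n)/\tau\rfloor$. In both cases $|j_{i+1}-j_i|\le CK$. The *itinerary* of $\pi$ consists of $(j_i)$ and the set of straight blocks.

Suppose that block $i$ is not straight. Let $i_0$ be the first index after the previous non-straight block, with $i_0=0$ if there is none. On $[i_0n,(i+1)n+\tau]$, the quantity $\pi_s-us$ moves more than $\tau$ from its initial value. This interval thus contributes at least $\tau-k\ge\tau/2$ to $V(\pi)$. These intervals overlap at most twice, so the number of non-straight blocks is at most
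$$4\delta L/\tau\le16\delta KN.\tag{9}$$

The three kinds of data partition $\mathcal S_L$ into at most $(CK)^{2N}$ deterministic classes.

*Step 2: cutting.* Fix a class $\mathcal C$. Apply (3) to $\mathcal C$ and $P_1$. This yields a family $\Gamma_0$ on block $0$ and a remainder on $[n,L]$. From time $n+\tau$ onward, each path of the remainder agrees with a path of $\mathcal C$. So the remainder crosses $P_2$. Continuing in this way, we obtain a family $\Gamma_i$ on each block $i$, with
$$F(\mathcal C)=\Phi(\mathcal C)\le\sum_{i=0}^{N-1}\Phi(\Gamma_i)-\sum_{i=1}^{N-1}\Phi(P_i).\tag{10}$$

A probe path has duration $\tau$ and meets $\pi$, so it stays within $\tau$ of $\pi$. This has two consequences.

- The family $\Gamma_i$ is contained in $\mathcal B_{i,J_i}$, where $\mathcal B_{i,J}$ is the family of all paths on block $i$ that start within $KW$ of $Jn$.
- If block $i$ is straight, then $\Gamma_i\subset T_u((in,\lfloor uin\rfloor+j_i\tau);W,KW)$, because $3\tau+1\le W$.

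Let $\xi_{i,j}$ be the translate of $\xi$ by $(in,\lfloor uin\rfloor+j\tau)$. Put
$$X_{i,J}=(\Phi(\mathcal B_{i,J})-M(W))_++\max_P\,(M(W)-\Phi(P))_+,$$
where $P$ runs over the probes based at $(in,x)$ with $x\in w\mathbb Z$ and $|x-Jn|\le KW$. Subtract $M(W)$ from each $\Phi(\Gamma_i)$ and $\Phi(P_i)$ in (10), and split into positive and negative parts. This gives
$$F(\mathcal C)\le M(W)+\sum_{i<N}X_{i,J_i}-\sum_{i\text{ straight}}\xi_{i,j_i}.\tag{11}$$

*Step 3: the first sum.* Lemmas 8 and 9 and (7) give
$$\|X_{i,J}\|_r\le C(K^\alpha+K^{1/r})S(W)\le CK^\alpha S(W).$$
Blocks of equal parity use disjoint rows. Since $r>2$, Lemma 4 and Markov's inequality show that, with probability at least $1/2$,
$$\max_{(J_i)}\sum_{i<N}X_{i,J_i}\le CNK^\alpha S(W).\tag{12}$$

*Step 4: the second sum.* The variables $\xi_{i,j}/S(W)$ lie in $[0,\lambda]$. For a fixed itinerary, Hoeffding's inequality, applied to each parity, gives
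$$\mathbb P\Big(\sum_{i<N}\xi_{i,j_i}\le N\big(\mathbb E\xi-\tfrac12S(W)\big)\Big)\le2e^{-cN/\lambda^2}.$$
By (9), the number of itineraries is at most $\sum_{m\le16\delta KN}\binom Nm(CK)^m$. Choose $\delta$ so small that this is at most $e^{cN/(2\lambda^2)}$ and that $16\delta K\lambda\le1/2$. This choice does not depend on $W$. Then, with probability tending to one, all itineraries satisfy
$$\sum_{i\text{ straight}}\xi_{i,j_i}\ge N(\mathbb E\xi-S(W)).\tag{13}$$

*Step 5: conclusion.* By Lemma 6, $F(\mathcal S_L)\ge-NS(W)$ with probability at least $3/4$ for large $N$. This event, (12) and (13) thus hold together with positive probability. Summing over the classes in (11) gives
$$-NS(W)\le2\beta^{-1}N\log(CK)+M(W)+CNK^\alpha S(W)-N(\mathbb E\xi-S(W)).$$
Divide by $N$ and let $N\to\infty$. By (5), $\beta^{-1}\log(CK)\le CK^\alpha S(W)$, which finishes the proof. ∎

## 6. Zigzags

### 6.1 Costs

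Let $\Gamma$ live on $[s,t]$, and place $b$ at some time $t'\ge t$. Define
$$\operatorname{cost}_x(\Gamma)=b_s(x)-\bigoplus_{\pi\in\Gamma,\ \pi_s=x}[H(\pi)+b_t(\pi_t)]\in[0,\infty],\qquad\operatorname{cost}(\Gamma)=\min_x\operatorname{cost}_x(\Gamma).$$
Costs do not change when a constant is added to $b_t$. By Lemma 7, their joint law with the rows before time $t$ is translation invariant and does not depend on $t'$. We need three further facts.

**(C1)** If $\Gamma_1,\Gamma_2$ cross, then $\operatorname{cost}(\Gamma_{12})\le\operatorname{cost}(\Gamma_1)+\operatorname{cost}(\Gamma_2)$.

To see this, restrict both families to their optimal starting points, apply (1), and discard the nonnegative cost of $\Gamma_{21}$.

**(C2)** Split $[s,t]$ into consecutive intervals. If the restrictions of paths in $\Gamma$ to these intervals lie in families $\Gamma^1,\dots,\Gamma^K$, then $\operatorname{cost}(\Gamma)\ge\sum_i\operatorname{cost}(\Gamma^i)$.

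This follows by summing over the pieces of a path, beginning with the last.

**(C3)** Let $\Gamma$ consist of all paths with $\pi_l\in I_l$ for $s\le l\le t$, where the $I_l$ are intervals. If $x'\le x\le x''$, then $\operatorname{cost}_x(\Gamma)\le\max\{\operatorname{cost}_{x'}(\Gamma),\operatorname{cost}_{x''}(\Gamma)\}$.

To prove this, let $\varphi_l(x)$ be the cost of obeying the constraints from $(l,x)$ onward. Then $\varphi_t=0$ on $I_t$, and $\varphi_l=\infty$ outside $I_l$. For $l<t$ and $x\in I_l$,
$$-\varphi_l(x)=\bigoplus_{e=0,1}[k_e-\varphi_{l+1}(x+e)],\qquad k_e=\omega^e_{l,x}+b_{l+1}(x+e)-b_l(x).$$
Since $k_0\oplus k_1=0$, the value $\varphi_l(x)$ lies between $\varphi_{l+1}(x)$ and $\varphi_{l+1}(x+1)$. By backward induction, each $\varphi_l$ is first nonincreasing and then nondecreasing. This gives (C3).

### 6.2 Gluing tubes along a route

Fix $v\in\{v_1,v_2\}$ and $w$, and put $\ell=Rw$. Let $\theta\in\{4,8\}$ satisfy $12v=\theta u_++(12-\theta)u_-$. Let $L\ge14\ell$ be a multiple of $\ell$. Put $t_i=\ell+12i\ell$, and let $n$ be the largest index with $t_n\le L-\ell$.

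A *route* is an integer sequence $j_0,\dots,j_n$ with steps $\pm1$. It determines a polygonal line through the points $(t_i,vt_i+2\rho\ell j_i)$. For a step $\pm1$, the line has slope $u_+$ for time $(\theta\pm2)\ell$ and then slope $u_-$ until $t_{i+1}$. The slopes alternate, and each of the $2n$ segments lasts between $2\ell$ and $10\ell$.

Extend the first segment back to time $0$ and the last one forward to time $L$, and call the resulting line $\zeta$. Then prolong each segment by time $\ell$ past each of its corners. Around the prolonged segments take tubes $T_1,\dots,T_{2n}$ of radius $w$, rounding their bases down to lattice points. Their durations belong to $\{\ell,2\ell,\dots,24\ell\}$.

Call a tube *elementary* if it has slope $u_\pm$, radius $w$ and one of these durations. For a lattice point $z=(t,x)$, let $\mathcal B(z)$ be the family of all paths on $[t,t+2\ell]$ that start within $w$ of $x$.

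**Lemma 11.** For each route there is a family $\Gamma$ on $[0,L]$ whose paths satisfy
$$|\pi_t-vt-2\rho\ell j_i|\le16\ell\qquad\text{whenever }|t-t_i|\le12\ell,\tag{14}$$
and such that, with $z_k$ the base of $T_k$,
$$\operatorname{cost}(\Gamma)\le\sum_{k=1}^{2n}\operatorname{cost}(T_k),\qquad\Phi(\Gamma)\ge\sum_{k=1}^{2n}\Phi(T_k)-\sum_{k=2}^{2n}\Phi(\mathcal B(z_k)).\tag{15}$$

Note that every $t\in[0,L]$ is within $12\ell$ of some $t_i$.

*Proof.* Let $s_k$ be the time of the $k$th corner. At times $s_k\pm\ell$, the two prolonged segments are $\rho\ell\ge60w$ apart, in opposite orders. So paths of $T_k$ and $T_{k+1}$ meet during $[s_k-\ell,s_k+\ell]$. These time intervals have disjoint interiors.

Start with $T_1$ and exchange successively with $T_2,T_3,\dots$, always keeping the family that starts at time $0$. The family discarded in the exchange with $T_k$ lies in $\mathcal B(z_k)$. Thus (C1) and (3) give (15).

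Every resulting path stays within $\rho\ell+w+1\le2\ell$ of $\zeta$. Since $\zeta(t)-vt$ is 1-Lipschitz, (14) follows. ∎

### 6.3 Lower fluctuations

Proposition 10 gives no control on rare large losses. The next lemma supplies this control in the interior directions.

**Lemma 12.** For $v\in\{v_1,v_2\}$, $K\in\mathbb N$ and all large $W$,
$$\|(M(W)-\Phi(T_v(W,KW)))_+\|_2\le C_KS(W).$$

*Proof.* Use the construction above with $L=KW$ and $w=W/m$, where $m\ge64R$ is dyadic. Put $J=m/(4R)$. By (14), a route with all $|j_i|\le J$ gives a family $\Gamma\subset T_v(W,KW)$.

Call a lattice point $z$ *good* if
$$\Phi(\mathcal B(z))\le M(w)+\lambda S(w)\qquad\text{and}\qquad\Phi(T)\ge M(w)-\lambda S(w)$$
for all 48 elementary tubes $T$ based at $z$. By Lemma 8 and Proposition 10, $z$ fails to be good with probability at most $C/\lambda$, provided $w\ge w_0(\lambda)$. Call a bond $(i,j)\to(i+1,j\pm1)$ *open* if the bases of its two tubes are good. These events have a finite range of dependence in $(i,j)$, which depends only on $\rho$.

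We use the standard contour argument for oriented percolation [4], on the sites with $0\le i\le n$, $|j|\le J$ and $i+j$ even. Suppose that there is no open route. Then the upper boundary of the set reachable from $\{i=0\}$ contains a self-avoiding dual path from $j=-J$ to $j=J$, of some length $k\ge2J$. At least half of its steps increase $j$, and each such step crosses a closed bond. There are at most $(n+1)4^k$ such dual paths. By finite-range dependence, each has probability at most $(C/\lambda)^{ck}$.

Fix $\lambda$ large, which also fixes a dyadic $w_0$. Since $n\le Km$, an open route exists with probability at least $1-C_Ke^{-cm}$. On that event, (15) and (7) give
$$\Phi(T_v(W,KW))\ge M(w)-4n\lambda S(w)\ge M(W)-C_Km^2S(W).$$

Thus $Z=(M(W)-\Phi(T_v(W,KW)))_+/S(W)$ satisfies
$$\mathbb P(Z>C_Km^2)\le C_Ke^{-cm}\qquad\text{for dyadic }m\in[64R,W/w_0].$$
Bounding $\Phi$ below by the weight of one path, and using (6) and $S(W)\ge1/W$, we also get $\|Z\|_p\le C_KW^2$. Hölder's inequality handles the range beyond $m=W/w_0$, and we obtain
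$$\mathbb EZ^2\le C_K+C_K\sum_mm^4e^{-cm}+C_KW^4e^{-cW}\le C_K.\qquad∎$$

## 7. The contraction

**Lemma 13.** Let $K\in\mathbb N$ and $\lambda\ge1$, and let $w$ be sufficiently large. Let $T$ be an elementary tube on $[s,s+d]$, and place $b$ at time $s+Kd$ or later. There is an event $G\in\mathcal F_{s-Kd,\,s+Kd}$ such that
$$\mathbb P(G^c)\le CK^\alpha/\lambda,\qquad\mathbb E[\operatorname{cost}(T);G]\le CK^{\alpha-1}S(w).$$

*Proof.* Let $u$ be the slope of $T$, and put $U=T_u(w/2,Kd)$. Let $\mathcal B$ be the family of all paths on $[0,Kd]$ with $|\pi_0|\le w/2$. Place $b$ at time $Kd$. Then $\langle a,U,b\rangle\le\langle a,\mathcal B,b\rangle-\operatorname{cost}(U)$, and so
$$\mathbb E[\operatorname{cost}(U)\mid\omega]\le\Phi(\mathcal B)-\Phi(U).$$
Let $G_0=\{M(w/2)-\Phi(U)\le\lambda S(w/2)\}$. Since $d\le24Rw$, Proposition 10, Lemma 8 and (7) give
$$\mathbb P(G_0^c)\le CK^\alpha/\lambda,\qquad\mathbb E[\operatorname{cost}(U);G_0]\le CK^\alpha S(w).$$

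For $0\le i<K$, the restrictions of paths in $U$ to $[id,(i+1)d]$ lie in $T^i=T_u((id,\lfloor uid\rfloor);w,d)$. By (C2), there is a deterministic $i$ with
$$\mathbb E[\operatorname{cost}(T^i);G_0]\le CK^{\alpha-1}S(w).$$
Translate $T^i$ onto $T$, and let $G$ be the corresponding translate of $G_0$. ∎

**Proposition 14.** $\sigma(W)/S(W)\to0$ as $W\to\infty$.

*Proof.* Fix $v\in\{v_1,v_2\}$, $K\in\mathbb N$ and $\lambda\ge1$, and let $W$ be large. Use Section 6.2 with $w=W/(32R)$, so that $\ell=W/32$. Put $q=\lceil80/\rho\rceil$ and $L=t_q+RW$. Let
$$T=T_v\big((t_q,\lfloor vt_q\rfloor);W,RW\big),$$
and let $\bar T$ be its extension to $[0,L]$.

Take two routes, one for each sign, with $j_i=\pm(q-i)$ for $i\le q$ and $|j_i|\le1$ afterwards. Let $\Gamma^\pm$ be the families given by Lemma 11. Since $2\rho\ell q\ge5W$, (14) shows that $\Gamma^+$ starts to the right of $4W$ and $\Gamma^-$ starts to the left of $-4W$. For $t\ge t_q$, their paths satisfy $|\pi_t-vt|\le18\ell\le W-1$. Hence $\Gamma^\pm\subset\bar T$. By (C3) and (15),
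$$\max_{|x|\le4W}\operatorname{cost}_x(\bar T)\le\sum_k\operatorname{cost}(T_k).\tag{16}$$
The sum runs over the elementary tubes of both routes. Their number is bounded independently of $W$, $K$ and $\lambda$.

Let $L'$ be the smallest multiple of $W$ that is at least $L+KW$. Place $a$ at time $-L'$ and $b$ at time $L'$. Let $\mathcal A$ be the family of all paths on $[-L',L']$ with $|\pi_0|\le4W$. Let $\mathcal A'\subset\mathcal A$ consist of the paths whose restriction to $[t_q,L]$ lies in $T$. Set
$$X=\langle a,\mathcal A,b\rangle-\langle a,\mathcal A',b\rangle\ge0 .$$
By (4),
$$M(4W)-\mathbb E\Phi(T)\le\mathbb EX.\tag{17}$$

Decomposing according to $\pi_0$ gives
$$X=\bigoplus_{|x|\le4W}[a_0(x)+b_0(x)]-\bigoplus_{|x|\le4W}[a_0(x)+b_0(x)-\operatorname{cost}_x(\bar T)].$$
So $X$ is at most the left side of (16). Let $G$ be the intersection of the events that Lemma 13 provides for the tubes $T_k$. Then, using (7),
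$$\mathbb E[X;G]\le CK^{\alpha-1}S(W),\qquad\mathbb P(G^c)\le CK^\alpha/\lambda.$$

To handle $G^c$, note that $\mathcal A'$ contains the tube $U=T_v((-L',\lfloor-vL'\rfloor);W/2,2L')$. Therefore
$$0\le\mathbb E[X\mid\omega]\le\big(\Phi(\mathcal A)-M(W/2)\big)_++\big(M(W/2)-\Phi(U)\big)_+ .$$
By Lemmas 8 and 12, the right side has $L^2$ norm at most $C_KS(W)$. The event $G$ depends only on $\omega$, so the Cauchy–Schwarz inequality gives $\mathbb E[X;G^c]\le C_K\lambda^{-1/2}S(W)$.

Insert these bounds in (17), for both choices of $v$. We obtain
$$\limsup_{W\to\infty}\frac{\sigma(W)}{S(W)}\le CK^{\alpha-1}+C_K\lambda^{-1/2}.$$
Let $\lambda\to\infty$ and then $K\to\infty$. ∎

## 8. Proof of Theorem 1

We first show that, under the standing assumption,
$$\sigma(w)\le S(w)\le C/w.\tag{18}$$
Let $w'$ attain the maximum in the definition of $S(w)$. If $\sigma(w')\le1/w'$, then $S(w)\le1/w$. Otherwise
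$$\kappa(w'/w)\,\sigma(w')=S(w)\ge\kappa(w'/w)\,S(w'),$$
so $\sigma(w')\ge S(w')$. By Proposition 14, $w'$ then belongs to a fixed finite set. Hence $S(w)\le(w'/w)\sigma(w')\le C/w$, which proves (18).

**Positive temperature.** If $\beta<\infty$, then (18) contradicts (5). So $g_\beta$ is affine on no nondegenerate interval, and being concave, it is strictly concave. This proves (a).

**Zero temperature.** Let $\beta=\infty$. By (5) and (18), $M$ is bounded. Jensen's inequality in $b$ gives $M(w)\ge\mathbb E\max_{|x|\le w}a(x)$, so $\sup a$ is integrable. Place $a$ at time $0$. By Lemma 7,
$$\mathbb E\sup a_1=\mathbb E\sup a.$$

For each $\varepsilon>0$, the random set $\{x:a(x)>\sup a-\varepsilon\}$ is nonempty and has a shift-invariant law. It is therefore infinite almost surely. It is also independent of row $0$. Hence, almost surely,
$$\sup a_1\ge\sup a+\bar\omega^e\qquad(e=0,1).$$
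Thus the normalized weights satisfy $\bar\omega^0,\bar\omega^1\le0$. For $u_-<v<u_+$ we also have
$$0=g(v)\le(1-v)\bar\omega^0+v\bar\omega^1,$$
so $\bar\omega^0=\bar\omega^1=0$. Undoing the normalization proves (b). ∎
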